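\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{setup}[prop]{Setup}
\newtheorem{expl}[prop]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\numberwithin{equation}{section}

\title{Explicit termination of general type MMPs in every dimension}
\author{Claude}
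\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula, valid in every dimension, that bounds the length of any MMP for a log smooth klt pair of general type or with a big boundary. The bound is singly exponential in the degree and in the inverse of the volume, and it does not involve the denominators of the boundary. For pairs of general type it also bounds the number of all models that an MMP can reach. For that count, single exponential growth is best possible.
\end{abstract}

\maketitle

\emph{All varieties below are defined over $\bC$.}

\section{Introduction}

For a klt pair that is of general type or has a big boundary, the minimal model program (MMP) with scaling terminates by \cite{BCHM}. Han, Liu and Zhuang \cite{HLZ25} used the index bounds of \cite{HQZ25} to treat arbitrary MMPs. They proved that for a pseudo-effective fivefold pair of this kind, the length of the MMP is bounded by an integer depending only on the pair. Hashizume \cite{Has26} has since proved the same for all klt pairs of general type or with a big boundary, in every dimension. See \cite{Amp26} for a log canonical extension.

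These theorems assert that a bound exists. For its size, the benchmark is \cite[Theorems 1.2 and 4.14]{HLZ25}. It applies to log smooth fourfold pairs whose degree, inverse volume, denominators and several topological invariants are at most $N$, and it gives the doubly exponential bound $M^M$ with $M=(2N)^9!$. We know of no comparable formula in dimension five or more.

Our main result gives such a formula in all dimensions. It needs fewer hypotheses and has one exponential fewer. For a smooth projective $n$-fold $X$ with a very ample divisor $H$, let $\rho$ be the Picard number. Let $\delta$ be the absolute value of the discriminant of the form $(\xi,\xi')\mapsto(\xi\cdot\xi'\cdot H^{n-2})$ on $H^2(X,\bZ)/\mathrm{torsion}$.

\begin{thm}[see Theorem \ref{thm:length} and Corollary \ref{cor:exp}]\label{main:length}
Let $n,N\ge2$ be integers. Let $(X,\Delta)$ be a projective log smooth pair of dimension $n$ whose coefficients are real numbers in $[0,1-\frac1N]$, and let $H$ be a very ample divisor on $X$. Suppose that
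\[
\vol(B)\ge\tfrac1N\qquad\text{and}\qquad (B\cdot H^{n-1})\le N
\]
for one of the divisors $B=K_X+\Delta$, $B=\Delta$, $B=-(K_X+\Delta)$. Then the number of steps of any $(K_X+\Delta)$-MMP is less than
\[
\bigl(2\delta N^{14n^2}\bigr)^{2\rho^3}\ \le\ 2^{\,n^2N^c},
\]
where $c$ is an effectively computable absolute constant.
\end{thm}

Compared with \cite[Theorem 1.2]{HLZ25}, the restriction $n=4$ is gone. So are the integrality of $N\Delta$ and all assumptions on strata, Picard numbers and algebraic homology. The constant $c$ does not depend on the dimension, and for fixed $(X,H)$ the bound is polynomial in $N$. A singular projective klt pair of general type or with a big boundary is handled by lifting its MMP to a log resolution, as in \cite[Lemma 2.6 and Section 4.3]{HLZ25}.

For pairs of general type we can count the outputs of all MMPs at once, and we determine how fast this count can grow. A \emph{model} of $(X,\Delta)$ is a $(K_X+\Delta)$-non-positive birational contraction to a projective $\bQ$-factorial variety (Definition \ref{defn:model}).

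\begin{thm}[see Theorem \ref{thm:models} and Example \ref{expl}]\label{main:models}
In Theorem \ref{main:length}, suppose that $B=K_X+\Delta$. Then $(X,\Delta)$ has at most
\[
\bigl(3\delta N^{14n^2}\bigr)^{\rho^2}\ \le\ 2^{\,n^2N^c}
\]
models. Conversely, for each $n\ge2$ there are such pairs, with $N$ arbitrarily large, whose MMPs pass through at least $2^{N/n}$ different models in total.
\end{thm}

In particular, this is an explicit bound on the number of marked $\bQ$-factorial minimal models. Compare the boundedness theorem of \cite{MST20}.

Two natural strengthenings are not proved here. We do not remove the bigness hypothesis; Corollary \ref{cor:slope} records what the method gives without it. We also do not know whether the length of a single MMP, as opposed to the number of models, is bounded by a polynomial in $N$ for fixed $n$.

\medskip

\noindent\textbf{Sketch of proof.} A model $\varphi\colon X\dashrightarrow X'$ and a divisor $E$ over $X$ define a curve class on the fixed variety $X$:
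\[
D\longmapsto \ord_E(\varphi_*D)-\ord_E(D).
\]
If two models give different classes for the same $E$, the difference defines a hyperplane in $N^1(X)_\bR$ that separates them. We show that it suffices to use lattice vectors of explicitly bounded length, and then count the regions of a hyperplane arrangement.

Bigness bounds the degree of the class by the log discrepancy of $E$, and Landi's theorem \cite{Lan26} provides enough divisors of log discrepancy at most $n$. The denominators are controlled by local volumes, which we estimate as in \cite{HQZ25}. A bound on Cartier indices would not be enough for a uniform count, because the lattice dual to the N\'eron--Severi lattice can be arbitrarily dense, already for quartic surfaces. We use local fundamental groups to place a bounded multiple of the class in integral homology instead. The Hodge index theorem then turns degree into length, and a triangulation bounds $\delta$.

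The existence of a bound for each pair of general type or with a big boundary is Hashizume's theorem. We do not use it, but we claim no priority for the qualitative part of the argument. The contribution here is the estimates.

\medskip

\noindent\textbf{Outline of the article.} Section \ref{sec:prelim} fixes the setup and states the results we quote. Section \ref{sec:classes} bounds the lengths and denominators of the curve classes. Section \ref{sec:explicit} contains the proofs of Theorems \ref{main:length} and \ref{main:models}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}

Our terminology is that of \cite{KM98}. The log discrepancy of a prime divisor $E$ over $X$ is written $A_{X,\Delta}(E)$, or $A_X(E)$ if $\Delta=0$. For an $\bR$-Cartier divisor $D$, we write $\ord_E(D)$ for the coefficient of $E$ in the pullback of $D$. A \emph{step} of an MMP is a divisorial contraction or a flip of an extremal ray.

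\begin{setup}\label{setup}
The data $n,N,(X,\Delta),H,B$ are as in Theorem \ref{main:length}. We put
\[
d:=(H^n),\qquad \tau:=2nN^{n+2},\qquad r_0:=(2n\tau)^n,\qquad R:=\delta N^{14n^2}.
\]
\end{setup}

This setup is in force unless we say otherwise.

\begin{defn}\label{defn:model}
A \emph{model} of $(X,\Delta)$ is a birational map $\varphi\colon X\dashrightarrow X'$ to a normal projective $\bQ$-factorial variety such that $\varphi^{-1}$ contracts no divisor and, with $\Delta':=\varphi_*\Delta$,
\[
A_{X,\Delta}(E)\le A_{X',\Delta'}(E)\quad\text{for every prime divisor $E$ over $X$.}
\]
Two models $\varphi,\psi$ are identified if $\psi\circ\varphi^{-1}$ is an isomorphism.
\end{defn}

Models are MMP type contractions in the sense of \cite{HQZ25}. Every finite sequence of steps of a $(K_X+\Delta)$-MMP is a model. For any model, $X'$ is klt and
\begin{equation}\label{eq:A}
A_{X,\Delta}(E)\le A_{X',\Delta'}(E)\le A_{X'}(E).
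\end{equation}

\subsection{Singularities}

We quote three theorems.

\begin{thm}[{\cite[Corollary 1.4]{Lan26}}]\label{thm:mld}
Let $x$ be a closed point of a klt variety $V$ of dimension $n$. Then there is a prime divisor $E$ over $V$ with center $x$ and $A_V(E)\le n$.
\end{thm}

The local volume $\hvol(x,V)$ is the infimum of $A_V(v)^n\vol(v)$ over the real valuations $v$ centered at $x$ with $A_V(v)<\infty$. Here
\[
\vol(v)=\lim_{t\to\infty}\frac{\dim \cO_{V,x}/\{f: v(f)\ge t\}}{t^n/n!}.
\]

\begin{thm}[{\cite{Bra21}, \cite[Corollary 1.4]{XZ21}}]\label{thm:pi1}
Let $x$ be a closed point of a klt variety $V$ of dimension $n$. Let $U$ be a sufficiently small conical, hence contractible, analytic neighborhood of $x$. Then the fundamental group of the smooth locus of $U$ is finite, of order at most $n^n/\hvol(x,V)$.
\end{thm}

\begin{thm}[{\cite[Theorem 12.1.3]{KM92}}]\label{thm:descent}
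Let $q\colon Y\to V$ be a projective resolution of a projective variety with rational singularities. If a class in $H^2(Y,\bQ)$ has degree zero on all curves contracted by $q$, then it lies in $q^*H^2(V,\bQ)$.
\end{thm}

\subsection{Numerical estimates}

\begin{lem}\label{lem:numerical}
In Setup \ref{setup} the following hold.
\begin{enumerate}
\item $d\le N^3$.
\item $B\sim_\bR \frac{1}{2nN^n}H+G$ for some $\bR$-divisor $G\ge0$ with $(G\cdot H^{n-1})\le N$.
\item $\ord_E(D)\le N\,(D\cdot H^{n-1})\,A_{X,\Delta}(E)$ for every $\bR$-divisor $D\ge0$ on $X$ and every prime divisor $E$ over $X$.
\item $4n^2d\,\tau\, r_0^2\,\delta\le R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0<u<\frac1N$. By Fujita approximation \cite[Theorem 11.4.4]{Laz04}, there are a projective resolution $\pi\colon Y\to X$ and an ample $\bQ$-divisor $A$ on $Y$ such that $\pi^*B-A$ is pseudo-effective and $(A^n)>u$. The sequence $s_k:=(A^k\cdot\pi^*H^{n-k})$ is log concave, with $s_0=d\ge1$ and $s_1\le N$. Hence $s_k\le N^k/d^{k-1}$ for $1\le k\le n$. Taking $k=n$ and letting $u\to\frac1N$ gives $d^{n-1}\le N^{n+1}$, which implies (1).

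Now take $u=\frac1{2N}$ and put $\varepsilon=\frac1{2nN^n}$. Then $n\varepsilon s_{n-1}\le\frac1{2N}<s_n$, so $A-\varepsilon\pi^*H$ is big by Siu's criterion \cite[Theorem 2.2.15]{Laz04}. Thus $B-\varepsilon H$ is big, and (2) follows.

The multiplicity of $D$ at any point is at most $(D\cdot H^{n-1})$. Since $X$ is smooth, this gives $\ord_E(D)\le(D\cdot H^{n-1})A_X(E)$ by \cite[Proposition 9.5.13]{Laz04}. Since $(X,\Supp\,\Delta)$ is log canonical, $A_X(E)\le N A_{X,\Delta}(E)$. This proves (3).

Finally, $4n^2\le2^{n+3}\le N^{n+3}$, so $2n\tau\le N^{2n+5}$. As $d\le\tau$ and $n\ge2$, we get
\[
4n^2d\,\tau\, r_0^2\le(2n\tau)^{2n+2}\le N^{(2n+5)(2n+2)}\le N^{14n^2}.\qedhere
\]
\end{proof}

\section{Curve classes attached to a model}\label{sec:classes}

In this section we attach curve classes on $X$ to each model. We show that suitable multiples of them are short vectors in a fixed Euclidean lattice.

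\subsection{Invariants}

Let $Q(\xi,\xi'):=(\xi\cdot\xi'\cdot H^{n-2})$ on $H^2(X,\bR)$. This form is nondegenerate by the hard Lefschetz theorem, so $\delta\ge1$. Let
\[
\Lambda:=N^1(X)_\bQ\cap\bigl(H^2(X,\bZ)/\mathrm{torsion}\bigr)
\]
be the N\'eron--Severi lattice. By the Hodge index theorem, $Q$ is negative definite on the orthogonal complement of $H$ in $N^1(X)_\bR$. Therefore
\[
\langle D,D'\rangle:=2\,Q(D,H)\,Q(D',H)-d\,Q(D,D')
\]
is a Euclidean inner product on $N^1(X)_\bR$, and it takes integer values on $\Lambda$. Explicitly, if $Q(D_0,H)=0$, then
\begin{equation}\label{eq:norm}
\|xH+D_0\|^2=x^2d^2+d\,|Q(D_0,D_0)|.
\end{equation}

We regard a curve class $\beta\in N_1(X)_\bR$ as a linear form on $N^1(X)_\bR$. We define $\beta^\sharp\in N^1(X)_\bR$ by $\beta=Q(\beta^\sharp,\cdot)$.

\begin{lem}\label{lem:norm}
For every $\beta\in\NE(X)$ we have $\|\beta^\sharp\|\le2nd\,\beta(H)$.
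\end{lem}

\begin{proof}
By the triangle inequality and continuity, we may assume that $\beta$ is the class of an irreducible curve. Let $\nu\colon C\to X$ be its normalization and let $e:=\beta(H)$. Write $\beta^\sharp=\frac edH+D_0$, so that $Q(D_0,H)=0$. The double point divisors of general projections to $\bP^{n+1}$ show that $(d-n-2)H-K_X$ is base point free (Mumford, see \cite{BM93}). Hence
\begin{equation}\label{eq:KC}
\beta(K_X)\le(d-n-2)e.
\end{equation}

Let $\Gamma\subseteq C\times X$ be the graph of $\nu$, and let $L$ be the ample line bundle $\nu^*\cO_X(H)\boxtimes\cO_X(H)$. The sheaf $\mathcal I_\Gamma\otimes L$ is generated by the $2\times2$ minors that cut out the diagonal of projective space. Let $\Sigma$ be the zero scheme of $n-1$ general sections of this sheaf.

Away from $\Gamma$, the scheme $\Sigma$ is a smooth surface by Bertini's theorem. It is also a smooth surface along $\Gamma$. Indeed, $N_\Gamma^\vee\otimes L$ is a globally generated bundle of rank $n$ on a curve, so $n-1$ general sections of it are everywhere independent. Being a complete intersection of ample divisors, $\Sigma$ is connected. As $N_\Gamma\cong\nu^*T_X$, on $\Sigma$ we have
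\[
\Gamma^2=-\beta(K_X)-2(n-1)e\ge-(d+n-4)e
\]
by \eqref{eq:KC}.

Let $F$ be the class of a fiber over $C$, and keep the same letters for classes pulled back from $X$. Since $L\equiv H+eF$, for $D,D'\in N^1(X)_\bR$ the intersection numbers on $\Sigma$ are
\[
D\cdot D'=(n-1)e\,Q(D,D'),\qquad D\cdot F=Q(D,H),\qquad D\cdot\Gamma=\beta(D).
\]
Moreover $\Gamma\cdot F=1$ and $F^2=0$. Thus $D_0$ and $\Gamma_0:=\Gamma-\frac1dH$ lie in $F^\perp$, where the intersection form of $\Sigma$ is negative semidefinite. We have
\[
D_0\cdot\Gamma_0=\beta(D_0)=Q(D_0,D_0),\qquad \Gamma_0^2=\Gamma^2+\tfrac{(n-3)e}{d}\ge-(d+n)e.
\]
The Cauchy--Schwarz inequality gives
\[
Q(D_0,D_0)^2\le(n-1)e\,|Q(D_0,D_0)|\cdot(d+n)e.
\]
So $|Q(D_0,D_0)|\le n(d+n)e^2$. By \eqref{eq:norm}, $\|\beta^\sharp\|^2\le(1+nd(d+n))e^2\le4n^2d^2e^2$.
\end{proof}

\subsection{Degrees}

\begin{defn}
Let $\varphi\colon X\dashrightarrow X'$ be a model and $E$ a prime divisor over $X$. For an $\bR$-divisor $D$ on $X$, put
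\[
\beta^\varphi_E(D):=\ord_E(\varphi_*D)-\ord_E(D).
\]
\end{defn}

Let $p\colon Y\to X$ and $q\colon Y\to X'$ be a common projective resolution on which $E$ appears. Then
\begin{equation}\label{eq:pullback}
q^*\varphi_*D-p^*D=\sum_{F\subseteq Y}\beta^\varphi_F(D)\,F,
\end{equation}
and this divisor is $q$-exceptional because $\varphi^{-1}$ contracts no divisor. If $D$ is nef, it is effective by the negativity lemma \cite[Lemma 3.39]{KM98}. Applying this to $\pm D$ when $D\equiv0$, we see that $\beta_E^\varphi$ depends only on the numerical class of $D$. Being non-negative on nef classes, it lies in $\NE(X)$. Taking $D=K_X+\Delta$ gives
\begin{equation}\label{eq:betaK}
\beta^\varphi_E(K_X+\Delta)=A_{X,\Delta}(E)-A_{X',\Delta'}(E).
\end{equation}

\begin{lem}\label{lem:degree}
We have $0\le\beta^\varphi_E(H)\le\tau A_{X'}(E)$. If $B=K_X+\Delta$, then moreover $\beta^\varphi_E(H)\le\tau A_{X,\Delta}(E)$.
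\end{lem}

\begin{proof}
Write $\beta=\beta^\varphi_E$ and $a=A_{X,\Delta}(E)$, and let $G$ be as in Lemma \ref{lem:numerical}(2). Since $\varphi_*G\ge0$, Lemma \ref{lem:numerical}(3) gives $-\beta(G)\le\ord_E(G)\le N^2a$. Hence
\begin{equation}\label{eq:degree}
\tfrac1{2nN^n}\,\beta(H)\le\beta(B)+N^2a.
\end{equation}
If $B=K_X+\Delta$, then $\beta(B)\le0$ by \eqref{eq:betaK}, and both assertions follow using \eqref{eq:A}. For the other two choices of $B$ we have
\[
\beta(\Delta)\le\ord_E(\Delta')=A_{X'}(E)-A_{X',\Delta'}(E),\qquad \beta(-(K_X+\Delta))=A_{X',\Delta'}(E)-a.
\]
In either case $\beta(B)\le A_{X'}(E)-a$ by \eqref{eq:A}. So the right side of \eqref{eq:degree} is at most $N^2A_{X'}(E)$.
\end{proof}

\subsection{Denominators}

The next lemma is the local volume estimate of \cite{HQZ25}, with the constants of our setup.

\begin{lem}\label{lem:volume}
For every model $\varphi\colon X\dashrightarrow X'$ and every closed point $x\in X'$, we have $\hvol(x,X')\ge(2\tau)^{-n}$.
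\end{lem}

\begin{proof}
Let $0\le D\sim_\bQ H$. By Lemmas \ref{lem:numerical} and \ref{lem:degree}, every prime divisor $E$ over $X$ satisfies
\[
\ord_E(\varphi_*D)=\ord_E(D)+\beta_E^\varphi(H)\le(Nd+\tau)A_{X'}(E)\le2\tau A_{X'}(E).
\]
So $(X',\frac1{2\tau}\varphi_*D)$ is log canonical. Hence $v(\varphi_*D)\le2\tau A_{X'}(v)$ for every valuation $v$ centered at $x$ with $A_{X'}(v)<\infty$.

Take $m$ such that $m\varphi_*H$ is Cartier. Trivializing this divisor at $x$, we get an embedding
\[
H^0(X,mH)\subseteq H^0(X',m\varphi_*H)\subseteq\cO_{X',x}.
\]
Every nonzero $f\in H^0(X,mH)$ has $v(f)\le2\tau mA_{X'}(v)$. Thus $H^0(X,mH)$ injects into $\cO_{X',x}/\{f:v(f)\ge2\tau mA_{X'}(v)+1\}$. Letting $m\to\infty$ gives
\[
1\le d\le(2\tau)^nA_{X'}(v)^n\vol(v).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:integral}
For every model $\varphi$ and every prime divisor $E$ over $X$, there is a positive integer $r\le r_0$ such that $r\delta\,(\beta_E^\varphi)^\sharp\in\Lambda$.
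\end{prop}

\begin{proof}
Let $p,q$ be as in \eqref{eq:pullback}, and let $E_1,\dots,E_s$ be the $q$-exceptional prime divisors. Their union is $\Ex(q)$, since $X'$ is $\bQ$-factorial. If $E$ is not among them, then $\beta^\varphi_E=0$. So assume that $E=E_1$, and write $\beta_j:=\beta^\varphi_{E_j}$.

Let $T$ be the $Q$-orthogonal complement of $N^1(X)_\bQ$ in $H^2(X,\bQ)$, so that $H^2(X,\bQ)=N^1(X)_\bQ\oplus T$. Extend each $\beta_j$ by zero on $T$. Then $\beta_j=Q(\beta_j^\sharp,\cdot)$ on all of $H^2(X,\bQ)$. We claim that
\begin{equation}\label{eq:descent}
p^*\xi+\sum_{j=1}^s\beta_j(\xi)[E_j]\in q^*H^2(X',\bQ)\qquad\text{for all }\xi\in H^2(X,\bQ).
\end{equation}
For $\xi\in N^1(X)_\bQ$ this is \eqref{eq:pullback}. By the hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes, the cohomology class of any curve on $X$ is $D\cdot H^{n-2}$ for some $D\in N^1(X)_\bQ$. So a class $\xi\in T$ has degree zero on all curves, and \eqref{eq:descent} follows from Theorem \ref{thm:descent}.

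Choose a general point $y\in E$ and put $x=q(y)$. Let $U$ be a neighborhood of $x$ as in Theorem \ref{thm:pi1}. The set $Z:=q(\Ex(q))$ has codimension at least two and contains the singular locus of $X'$. So $\pi_1(U\setminus Z)$ is the fundamental group of the smooth locus of $U$. Let $r$ be its order. By Theorem \ref{thm:pi1} and Lemma \ref{lem:volume}, $r\le n^n(2\tau)^n=r_0$.

Let $\mathbb D\subseteq q^{-1}(U)$ be a small holomorphic disc that is transverse to $E$ at $y$ and meets $\Ex(q)$ nowhere else. Its boundary is a loop in $q^{-1}(U\setminus Z)\cong U\setminus Z$. Hence $r\,\partial\mathbb D=\partial\sigma$ for some integral $2$-chain $\sigma$ in $q^{-1}(U\setminus Z)$.

The integral $2$-cycle $z:=r\mathbb D-\sigma$ satisfies $z\cdot E_1=r$ and $z\cdot E_j=0$ for $j\ge2$. It pairs to zero with $q^*H^2(X',\bQ)$, because $q_*z$ lies in the contractible set $U$. Evaluating \eqref{eq:descent} on $z$, we find
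\[
Q(r\beta_1^\sharp,\xi)=r\beta_1(\xi)=-\xi\cdot p_*z\in\bZ\qquad\text{for all }\xi\in H^2(X,\bZ).
\]
So $r\beta_1^\sharp$ lies in the $Q$-dual of the lattice $H^2(X,\bZ)/\mathrm{torsion}$. That lattice has index $\delta$ in its dual. Hence $r\delta\beta_1^\sharp$ is integral, and it belongs to $\Lambda$.
\end{proof}

\begin{cor}\label{cor:difference}
Let $\varphi,\psi$ be models, let $E$ be a prime divisor over $X$, and put $\gamma:=\beta_E^\psi-\beta_E^\varphi$. There is a positive integer $b\le r_0^2\delta$ with $b\gamma^\sharp\in\Lambda$. If $\beta_E^\varphi(H)\le n\tau$ and $\beta_E^\psi(H)\le n\tau$, then $\|b\gamma^\sharp\|\le R$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:integral}, applied to both models. For the second, Lemma \ref{lem:norm} gives $\|\gamma^\sharp\|\le4n^2d\tau$, and we conclude by Lemma \ref{lem:numerical}(4).
\end{proof}

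\section{Explicit termination}\label{sec:explicit}

We now separate models by hyperplanes and count. For $S\ge1$, an \emph{$S$-region} is a connected component of the complement in $N^1(X)_\bR$ of the hyperplanes
\[
\{Q(\lambda,\cdot)=0\},\qquad 0\ne\lambda\in\Lambda,\quad\|\lambda\|\le S.
\]

\subsection{General type case}

\begin{thm}\label{thm:models}
In Setup \ref{setup}, suppose that $B=K_X+\Delta$. Then $(X,\Delta)$ has at most $(3R)^{\rho^2}$ models.
\end{thm}

The proof uses two lemmas, which hold for all three choices of $B$.

\begin{lem}\label{lem:regions}
There are at most $(3S)^{\rho^2}$ $S$-regions.
\end{lem}

\begin{proof}
Nonzero vectors of $\Lambda$ have length at least $1$, so the open balls of radius $\frac12$ around lattice points are disjoint. Comparing volumes, at most $(2S+1)^\rho\le(3S)^\rho$ lattice points have length at most $S$, and one of them is the origin. An arrangement of $h$ hyperplanes in $\bR^\rho$ has at most $\sum_{k\le\rho}\binom hk\le(h+1)^\rho$ regions.
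\end{proof}

Let $\varphi\colon X\dashrightarrow X'$ be a model, with $p,q$ as in \eqref{eq:pullback}, and let $F_1,\dots,F_l$ be the prime divisors it contracts. Let $\cC(\varphi)\subseteq N^1(X)_\bR$ be the set of classes
\[
p_*q^*A+\sum a_jF_j,\qquad A\text{ an ample $\bR$-divisor on }X',\quad a_j>0.
\]
This formula defines a linear map $N^1(X')_\bR\oplus\bR^l\to N^1(X)_\bR$. The map is surjective, since $D-p_*q^*\varphi_*D$ is supported on the $F_j$ for every $D$. So $\cC(\varphi)$ is a nonempty open cone.

\begin{lem}\label{lem:separate}
Let $\varphi,\psi$ be models and $E$ a prime divisor over $X$. If $\gamma:=\beta^\psi_E-\beta^\varphi_E$ is nonzero, then $\gamma>0$ on $\cC(\varphi)$ and $\gamma<0$ on $\cC(\psi)$.
\end{lem}

\begin{proof}
By definition,
\begin{equation}\label{eq:gamma}
\gamma(D)=\ord_E(\psi_*D)-\ord_E(\varphi_*D).
\end{equation}
Represent a class in $\cC(\varphi)$ by $M=p_*q^*A+\sum a_jF_j$, where $A$ is effective and its support does not contain the center of $E$. Then $M\ge0$ and $\varphi_*M=A$, so $\gamma(M)=\ord_E(\psi_*M)\ge0$. A nonzero linear form that is non-negative on an open set is positive on it. The other assertion follows by exchanging $\varphi$ and $\psi$.
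\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
Each cone $\cC(\varphi)$ is open, so it meets some $R$-region. Let $\varphi\colon X\dashrightarrow X'$ and $\psi\colon X\dashrightarrow X''$ be models whose cones meet the same $R$-region. By Lemma \ref{lem:regions}, it suffices to show that $\psi\circ\varphi^{-1}$ is an isomorphism.

Let $x\in X''$ be any closed point. By Theorem \ref{thm:mld}, there is a prime divisor $E$ with center $x$ and $A_{X''}(E)\le n$. Then $A_{X,\Delta}(E)\le n$ by \eqref{eq:A}. The second assertion of Lemma \ref{lem:degree} therefore bounds both $\beta^\varphi_E(H)$ and $\beta^\psi_E(H)$ by $n\tau$.

Put $\gamma=\beta_E^\psi-\beta_E^\varphi$. If $\gamma\ne0$, then $\{\gamma=0\}$ is one of the hyperplanes defining the $R$-regions, by Corollary \ref{cor:difference}. It separates the two cones by Lemma \ref{lem:separate}, contrary to our assumption. So $\gamma=0$. By \eqref{eq:gamma}, for every effective divisor $D$ on $X$,
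\begin{equation}\label{eq:avoid}
\ord_E(\varphi_*D)=0\quad\Longrightarrow\quad x\notin\Supp(\psi_*D).
\end{equation}

Apply \eqref{eq:avoid} to a prime divisor $D$ contracted by $\varphi$. As $x$ is arbitrary, $\psi$ also contracts $D$. By symmetry, $\psi\circ\varphi^{-1}$ is an isomorphism in codimension one.

Now fix a very ample linear system on $X'$. For each $x$ it has a member that does not contain the center of $E$. By \eqref{eq:avoid}, the strict transform of this member on $X''$ avoids $x$. So the strict transform of the linear system has no base point, and $\varphi\circ\psi^{-1}$ is a morphism. By symmetry, its inverse is a morphism too.
\end{proof}

\subsection{Length of an MMP}

For the other choices of $B$, Lemma \ref{lem:degree} controls $\beta_E^\varphi$ only on models where $E$ has small log discrepancy. Along a single MMP we can make up for this, because all the contracted rays lie on one side of the hyperplane defined by $K_X+\Delta$.

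\begin{thm}\label{thm:length}
In Setup \ref{setup}, every $(K_X+\Delta)$-MMP has fewer than $(2R)^{2\rho^3}$ steps.
\end{thm}

\begin{proof}
Consider $m$ steps $X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_m$. Let $\varphi_k\colon X\dashrightarrow X_k$ be the resulting models. Write $\Delta_k=(\varphi_k)_*\Delta$ and $\beta^k_E=\beta_E^{\varphi_k}$, and note that $\beta_E^0=0$.

The $k$-th step is a diagram $X_{k-1}\to Z_k\leftarrow X_k$, in which the second arrow is the identity if the step is divisorial. Choose a curve $C_k\subseteq X_{k-1}$ that is contracted to a point $z_k\in Z_k$, and put
\[
\ell_k(D):=((\varphi_{k-1})_*D\cdot C_k).
\]
Thus $\ell_k(K_X+\Delta)<0$.

If $\ell_k(D)=0$, then $(\varphi_{k-1})_*D$ is numerically trivial over $Z_k$. By the negativity lemma, it then has the same pullback to a common resolution as $(\varphi_k)_*D$. So $\beta_E^k-\beta_E^{k-1}$ is a multiple of $\ell_k$. Evaluating on $K_X+\Delta$ and using \eqref{eq:betaK}, we get
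\begin{equation}\label{eq:increment}
\beta^k_E-\beta^{k-1}_E=\frac{A_{X_k,\Delta_k}(E)-A_{X_{k-1},\Delta_{k-1}}(E)}{-\ell_k(K_X+\Delta)}\cdot\ell_k.
\end{equation}
By \cite[Lemma 3.38]{KM98}, the coefficient is non-negative, and it is positive when the center of $E$ on $Z_k$ is $z_k$.

By Theorem \ref{thm:mld}, we can choose prime divisors $E_k^-$ and $E_k^+$, both with center $z_k$ on $Z_k$, such that $A_{X_{k-1}}(E_k^-)\le n$ and $A_{X_k}(E_k^+)\le n$. Lemma \ref{lem:degree} gives
\begin{equation}\label{eq:Epm}
\beta^{k-1}_{E_k^-}(H)\le n\tau,\qquad\beta^k_{E_k^+}(H)\le n\tau.
\end{equation}

\smallskip
\noindent\emph{Step 1. Some positive multiple $c_k$ of $\ell_k^\sharp$ lies in $\Lambda$ and has length at most $R$.}

If $\ell_k(H)\ge0$, take $E=E_k^+$. Then $\beta_E^{k-1}(H)\le\beta_E^k(H)\le n\tau$ by \eqref{eq:increment} and \eqref{eq:Epm}. If $\ell_k(H)<0$, take $E=E_k^-$. Then $\beta_E^k(H)\le\beta_E^{k-1}(H)\le n\tau$. In both cases Corollary \ref{cor:difference} applies to $\beta_E^k-\beta_E^{k-1}$, which is a positive multiple of $\ell_k$.

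Note that all the $c_k$ lie in the open half-space $\{Q(\cdot,K_X+\Delta)<0\}$.

\smallskip
\noindent\emph{Step 2. Put $S:=R^2(2R)^{\rho-1}$. For $0\le i<j\le m$, no $S$-region meets both $\cC(\varphi_i)$ and $\cC(\varphi_j)$.}

Take $E=E_j^+$ and $\gamma=\beta_E^j-\beta_E^i$. By \eqref{eq:increment}, there are real numbers $t_1,\dots,t_j\ge0$ with $t_j>0$ such that
\[
(\beta^j_E)^\sharp=\sum_{k=1}^jt_kc_k,\qquad\gamma^\sharp=\sum_{k=i+1}^jt_kc_k.
\]
In particular $\gamma(K_X+\Delta)<0$, so $\gamma\ne0$. By Lemma \ref{lem:norm} and \eqref{eq:Epm}, $\|(\beta_E^j)^\sharp\|\le2n^2d\tau$. Lemma \ref{lem:cancel} below now gives
\[
\|\gamma^\sharp\|\le R\sum_{k=1}^jt_k\le R\,(2R)^{\rho-1}\cdot2n^2d\tau.
\]
By Corollary \ref{cor:difference}, $b\gamma^\sharp\in\Lambda$ for some positive integer $b\le r_0^2\delta$. By Lemma \ref{lem:numerical}(4), $\|b\gamma^\sharp\|\le S$. So $\{\gamma=0\}$ is one of the hyperplanes defining the $S$-regions, and it separates the two cones by Lemma \ref{lem:separate}.

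\smallskip
Each of the $m+1$ open cones $\cC(\varphi_i)$ meets some $S$-region. Since $3S\le(2R)^{\rho+1}$, Step 2 and Lemma \ref{lem:regions} yield
\[
m+1\le(2R)^{\rho^2(\rho+1)}\le(2R)^{2\rho^3}.\qedhere
\]
\end{proof}

It remains to prove the lattice estimate used in Step 2. It does not depend on the half-space, which is why the denominators of $\Delta$ do not enter the bound.

\begin{lem}\label{lem:cancel}
Let $c_1,\dots,c_j\in\Lambda$ have length at most $R$, and suppose that some linear form is negative on all of them. Then for all $t_1,\dots,t_j\ge0$,
\[
\sum t_k\le(2R)^{\rho-1}\Bigl\|\sum t_kc_k\Bigr\|.
\]
\end{lem}

\begin{proof}
Let $u$ be the point of the convex hull of the $c_k$ that is closest to the origin. Then $u\ne0$, and we must show that $\|u\|\ge(2R)^{1-\rho}$.

The affine hyperplane $\{\langle\cdot,u\rangle=\|u\|^2\}$ supports the convex hull at $u$. By Carath\'eodory's theorem, after renumbering, $u$ is a convex combination of affinely independent vectors $c_1,\dots,c_l$ in this hyperplane. As the hyperplane misses the origin, they are linearly independent. So $l\le\rho$, and their Gram determinant is a positive integer.

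The square root of this determinant is the volume of the parallelepiped spanned by $c_1,c_2-c_1,\dots,c_l-c_1$. Replacing the first vector $c_1$ by $u$ does not change the volume, since $u-c_1$ is in the span of the others. Therefore $1\le\|u\|(2R)^{l-1}$.
\end{proof}

\subsection{Bounds in terms of $n$ and $N$}

Finally we bound $\rho$ and $\delta$. The estimate for torsion in terms of a triangulation is due to Gabber; see \cite{Sou99}.

\begin{lem}\label{lem:delta}
There is an effectively computable absolute constant $c_0\ge1$ with the following property. For every smooth projective variety $X$ of dimension $n\ge2$ and every very ample divisor $H$ of degree $d=(H^n)$,
\[
\rho\le(2d)^{c_0}\qquad\text{and}\qquad\log_2\delta\le(2d)^{c_0}.
\]
\end{lem}

\begin{proof}
Let $V=X$ if $n\le3$, and let $V$ be a smooth three-dimensional linear section of $X$ otherwise. By the Lefschetz hyperplane theorem, $H^2(X,\bZ)\cong H^2(V,\bZ)$, compatibly with the forms $Q$. After a general projection, $V$ is embedded in $\bP^7$ with hyperplane class $H|_V$. There it is cut out set-theoretically by forms $f_i$ of degree $d$.

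The unit circle bundle of $\cO_V(-1)$ is
\[
L=\Bigl\{z\in\bC^8:\ (|z|^2-1)^2+\sum|f_i(z)|^2=0\Bigr\}.
\]
This is a compact subset of $\bR^{16}$ defined by one real polynomial of degree at most $4d$. By the effective triangulation theorem \cite[Theorem 5.43 and Chapter 11]{BPR06}, a compact subset of $\bR^k$ defined by one polynomial of degree $e\ge2$ has a triangulation with $e^{2^{O(k)}}$ simplices, with an effective implied constant. Here $k=16$ is fixed. So $L$ has a triangulation with $s\le(4d)^{c_1}$ simplices, for an absolute constant $c_1$.

The Gysin sequence $H^0(V,\bZ)\to H^2(V,\bZ)\to H^2(L,\bZ)$ gives $\rho\le b_2(V)\le s+1$. If $n=2$, then $\delta=1$ by Poincar\'e duality.

Suppose that $n\ge3$. The cokernel of multiplication by $H$ from $H^2(V,\bZ)$ to $H^4(V,\bZ)$ is finite by the hard Lefschetz theorem. By Poincar\'e duality it has a quotient of order $\delta$, and by the Gysin sequence it embeds in $H^4(L,\bZ)$. Hence
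\[
\delta\le|H^4(L,\bZ)_{\rm tors}|=|H_3(L,\bZ)_{\rm tors}|.
\]
The last group is the torsion subgroup of the cokernel of the simplicial boundary map $\partial_4$. Its order divides every minor of $\partial_4$ whose size is the rank of $\partial_4$. The columns of $\partial_4$ have Euclidean length $\sqrt5$, so Hadamard's inequality gives $\delta\le5^{s/2}$. The lemma follows.
\end{proof}

\begin{cor}\label{cor:exp}
In Setup \ref{setup} we have $(3R)^{\rho^2}\le(2R)^{2\rho^3}\le2^{\,n^2N^c}$, where $c:=16c_0+5$.
\end{cor}

\begin{proof}
The first inequality is clear. Since $2d\le N^4$, Lemma \ref{lem:delta} bounds $\rho$ and $\log_2\delta$ by $N^{4c_0}$. Thus
\[
2\rho^3\log_2(2R)=2\rho^3\,(1+\log_2\delta+14n^2\log_2N)\le32\,n^2N^{16c_0}\le n^2N^c.\qedhere
\]
\end{proof}

\begin{expl}\label{expl}
Fix $n\ge2$. Let $V\subseteq\bP^{n+1}$ be a smooth hypersurface of degree $n+3$, so that $K_V$ is the hyperplane class $h$. Cut $V$ with $n$ general hypersurfaces of degree $l$. Let $X$ be the blowup of the resulting $k=(n+3)l^n$ points, with exceptional divisors $E_1,\dots,E_k$.

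The divisor $H=(l+1)h-\sum E_j$ is very ample, $\vol(K_X)=n+3$, and
\[
(K_X\cdot H^{n-1})=(n+3)(l+1)^{n-1}+(n-1)k\le nk
\]
for $l\gg0$. So $(X,0)$ satisfies Setup \ref{setup} with $B=K_X$ and $N=nk$. Any subset of the $E_j$ can be contracted by steps of a $K_X$-MMP. This gives $2^{N/n}$ different models.
\end{expl}

\begin{proof}[Proof of Theorems \ref{main:length} and \ref{main:models}]
Combine Theorems \ref{thm:length} and \ref{thm:models} with Corollary \ref{cor:exp} and Example \ref{expl}.
\end{proof}

We end with an application that needs no bigness. A long MMP must contract a ray on which $K_X+\Delta$ is very small compared with $H$.

\begin{cor}\label{cor:slope}
Let $(X,\Delta)$ be any projective log smooth klt pair of dimension $n\ge2$, and let $H$ be very ample. There is a constant $C>0$, depending only on $(X,\Delta)$ and $H$, with the following property. In every sequence of $m\ge1$ steps of a $(K_X+\Delta)$-MMP, some step contracts a curve $\Gamma\subseteq X_k$ with
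\[
(H_k\cdot\Gamma)\ge C\,m^{1/(28n^3\rho^3)}\cdot|((K_{X_k}+\Delta_k)\cdot\Gamma)|,
\]
where $H_k$ is the pushforward of $H$.
\end{cor}

\begin{proof}
Let $\mu$ be the largest of the ratios $(H_k\cdot\Gamma)/|((K_{X_k}+\Delta_k)\cdot\Gamma)|$ over the $m$ steps. Choose $\mu_0>0$ such that $H+\mu_0(K_X+\Delta)$ is ample. The first step shows that $\mu\ge\mu_0$.

Put $\lambda=\lfloor\mu\rfloor+2$, and take $H$ general in its linear system. The given steps are then steps of a $(K_X+\Delta+\frac1\lambda H)$-MMP. The pair $(X,\Delta+\frac1\lambda H)$ satisfies Setup \ref{setup} with $B=\Delta+\frac1\lambda H$ and $N=N_0\lambda^n$, where $N_0$ depends only on $(X,\Delta)$ and $H$. Theorem \ref{thm:length} gives $m\le C'\lambda^{28n^3\rho^3}$, with $C'$ independent of the MMP. Since $\lambda\le(1+2/\mu_0)\mu$, the claim follows.
\end{proof}

\end{document}
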